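# Anomalous transport: a converse to Guarneri's inequality

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We bound quantum diffusion in homogeneous solids from above by the density of states alone, in any dimension. Let $D$ be the box dimension of the spectrum of a covariant Hamiltonian with rapidly decaying hopping. The growth exponent of the $q$-th moment of the position is at most the generalized dimension $D_{1-q}\le D$ of the density of states if $q\le1$, and at most $1-(1-D)/q$ if $q\ge1$. These bounds hold on average and almost surely, without time averaging. The diffusion exponent in the anomalous Drude formula is at most $(1+D)/2$ as soon as the Hamiltonian is twice differentiable. For each $0<D<1$ we construct a Hamiltonian attaining all these bounds at once.

## 1 Introduction

### 1.1 Slow transport and thin spectra

The conductivity of an aperiodic solid depends on how a wave packet spreads between two collisions. Schulz-Baldes and Bellissard [SB] made this precise for covariant Hamiltonians on $\mathbb Z^d$. If the averaged mean square displacement grows like $t^{2\sigma_{\rm diff}}$, the conductivity at relaxation time $\tau$ obeys the anomalous Drude formula

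$$\sigma\;\sim\;\tau^{2\sigma_{\rm diff}-1}\qquad(\tau\to\infty).\tag{1}$$

They also confined the exponent to the range

$$\frac1d\,\alpha^+_{\rm LDOS}\;\le\;\sigma_{\rm diff}\;\le\;1,\tag{2}$$

where $\alpha^+_{\rm LDOS}$ is the Hausdorff dimension of the spectral measures. The left inequality is Guarneri's.

The poor conductivity of quasicrystals is attributed to slow spreading, so it calls for an upper bound. But the right side of (2) contains no spectral information. We replace it by

$$\sigma_{\rm diff}\;\le\;\frac{1+D}{2},\tag{3}$$

where $D$ is the upper box dimension of the spectrum. The conductivity therefore grows at most like $\tau^{D+o(1)}$. We also bound all other moments of the position, and show that the bounds are optimal.

The heuristic reason is a count of channels in the spirit of Landauer [Lan] and of Edwards and Thouless [ET]. During a time $t$, a unit area of a hyperplane transmits a bounded number of particles per energy window of width $1/t$. Windows in gaps transmit nothing. In a homogeneous medium, the number of particles transmitted per unit area is the mean displacement. Hence the mean displacement should not exceed the number of windows needed to cover the spectrum.

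### 1.2 Earlier bounds

General lower bounds on spreading are due to Guarneri, Combes and Last [Gua, Com, Las], with multifractal refinements in [BGT1]. Point spectrum excludes ballistic motion [Sim]. However, very singular spectral measures are compatible with almost ballistic motion [RJLS, KL], so their continuity properties give no upper bound on the exponents.

The known upper bounds use additional information:

- self-similarity, for Jacobi matrices of Julia sets [GSB, BSB];
- solutions or transfer matrices, in one dimension [KKL, DT];
- decay of finite volume Green functions, in any dimension [SS].

There are also precise results for particular models, such as the recent ones for Sturmian Hamiltonians [Cao].

Closest in spirit to our work is that of Breuer, Last and Strauss [BLS] on one-dimensional Schrödinger operators. They obtain stretched exponential tail bounds when the eigenvalues in a box of size $L$ form tight clusters of at least $L^\xi$ points with $\xi>2/3$. Smaller $\xi$ is allowed under self-similarity assumptions. Our tail bounds are only polynomial and involve an average over the medium. In exchange, they hold in every dimension and need no assumption on the structure of the spectrum. We know of no earlier general upper bound in terms of the density of states (DOS).

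Piéchon [Pie] proposed, for the Fibonacci and Harper models, that the exponent of the $q$-th moment equals the dimension $D_{1-q}$ of the DOS. This relation holds for Julia sets [Man, GSB, BSB]. Bellissard, Guarneri and Schulz-Baldes [BGS] proved it as a lower bound for two-dimensional magnetic Hamiltonians with flux of Roth type and $q<1$. We show that it is a universal upper bound for $q\le1$, and that this fails for every $q>1$.

### 1.3 Overview

Chapter 2 states the results. Chapter 3 proves a maximal inequality for perturbations of small rank and deduces the bounds on the moments. Chapter 4 treats the conductivity. Chapter 5 constructs the extremal Hamiltonians.

## 2 Notations and results

### 2.1 Covariant Hamiltonians and their exponents

Let $T$ be a measure preserving action of $\mathbb Z^d$ on a standard probability space $(\Omega,\mathbf P)$, with expectation $\mathbf E$. Let $U(a)$ be the magnetic translations on $\ell^2(\mathbb Z^d)$. We denote by $\mathcal M$ the von Neumann algebra of bounded measurable families $A=(A_\omega)$ with $U(a)A_\omega U(a)^{-1}=A_{T^a\omega}$. It carries the faithful normal tracial state

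$$\mathcal T(A)=\mathbf E\,\langle0|A_\omega|0\rangle .$$

Put $\partial_jA=i[X_j,A]$, where $X_j$ is the $j$-th position operator. We write $A\in C^k$ if its derivatives up to order $k$ belong to $\mathcal M$. This class contains the class $C^k(\mathcal A)$ of [SB]. We say that $A$ has range $R$ if $\langle n|A_\omega|n'\rangle=0$ for $|n-n'|>R$.

Let $H=H^*\in\mathcal M$ have spectral projections $\Pi(\Delta)$. Its DOS is $\mathcal N(\Delta)=\mathcal T(\Pi(\Delta))$. The support $\Sigma$ of $\mathcal N$ is the spectrum of $H$. If $\mathbf P$ is ergodic, which we do not need, $\Sigma$ is almost surely the spectrum of $H_\omega$.

Let $\mathcal I_t$ be the partition of $\mathbb R$ into the intervals $[l/t,(l+1)/t)$, $l\in\mathbb Z$. Write $\lim^+$ for $\limsup$ and $\lim^-$ for $\liminf$, as $t\to\infty$. For $0\le s<1$ put

$$Z_s(t)=\sum_{I\in\mathcal I_t,\ \mathcal N(I)>0}\mathcal N(I)^s,\qquad D_s^\pm={\lim}^\pm\frac{\log Z_s(t)}{(1-s)\log t}.$$

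The numbers $D_0^\pm$ are the upper and lower box dimensions of $\Sigma$. For $s>0$, the $D_s^\pm$ are the usual generalized dimensions of $\mathcal N$ [BGT2]. Hölder's inequality gives $1\le Z_s\le Z_0^{1-s}$, so that $0\le D^\pm_s\le D_0^\pm\le1$.

For $q>0$ we consider the moments

$$M_q(\omega,u)=\sum_n|n|^q\,|\langle n|e^{-iuH_\omega}|0\rangle|^2,$$

$$M_q^*(t)=\mathbf E\sup_{|u|\le t}M_q(\omega,u),\qquad \bar M_q(t)=\int_0^t\frac{du}t\,\mathbf E\,M_q(\omega,u).$$

**Definition 1** *The transport exponents are*

$$\gamma_q^\pm={\lim}^\pm\frac{\log(1+M_q^*(t))}{q\log t},\qquad \bar\gamma_q^\pm={\lim}^\pm\frac{\log(1+\bar M_q(t))}{q\log t}.$$

Clearly $\bar\gamma_q^\pm\le\gamma_q^\pm$. The upper and lower exponents of $M_q(\omega,t)$ itself are also almost surely at most $\gamma_q^\pm$. This follows from the Borel–Cantelli lemma along $t=2^i$ for the upper one, and from Fatou's lemma for the lower one. It is thus enough to bound $\gamma_q^\pm$.

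### 2.2 Upper bounds on wave packet spreading

The basic quantity is

$$P_j^*(L,t)=\mathbf E\sup_{|u|\le t}\ \sum_{|n_j|\ge L}|\langle n|e^{-iuH_\omega}|0\rangle|^2 .$$

**Theorem 1** *Let $t>0$ and let $L,R\ge1$ be integers.*

**i)** *If $H$ has range $R$, then*

$$P_j^*(L,t)\le100\sum_{I\in\mathcal I_t}\min\Big\{\frac RL,\mathcal N(I)\Big\}.$$

**ii)** *If $H\in C^k$ with $k\ge2$, then for every $R$,*

$$P_j^*(L,t)\le200\sum_{I\in\mathcal I_t}\min\Big\{\frac RL,\mathcal N(I)\Big\}+C_k\,\|\partial_j^kH\|\,\frac{t\,R^{1-k}}L .$$

The constant in i) does not depend on the dimension, the potential, the hopping amplitudes or the magnetic field.

The first consequence concerns the bulk of the wave packet. The packing dimension $\dim_P\mathcal N$ is the $\mathcal N$-essential supremum of $\limsup_{\epsilon\downarrow0}\log\mathcal N([E-\epsilon,E+\epsilon])/\log\epsilon$.

**Corollary 1** *If $H\in C^\infty$ and $\gamma>\dim_P\mathcal N$, then $P_j^*(\lceil t^\gamma\rceil,t)\to0$ as $t\to\infty$.*

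**Theorem 2** **i)** *If $H\in C^k$ with $k\ge2$, and $0<q\le1$, then*

$$\gamma_q^\pm\le D^\pm_{1-q}+\frac{1-D^\pm_{1-q}}k .$$

**ii)** *If $H\in C^\infty$, then*

$$\gamma_q^\pm\le D^\pm_{1-q}\quad(0<q\le1),\qquad \gamma_q^\pm\le1-\frac pq\,(1-D^\pm_{1-p})\quad(0<p\le\min\{1,q\}).$$

*In particular, for all $q>0$,*

$$\gamma_q^\pm\le\max\Big\{D_0^\pm,\ 1-\frac{1-D_0^\pm}q\Big\}.\tag{4}$$

**Remark 1** Let $H$ be a smooth self-adjoint element of the rotation algebra with flux of Roth type, acting on $\ell^2(\mathbb Z^2)$. Part (i) of the Main Theorem of [BGS] implies $\gamma_q^\pm\ge D^\pm_{1-q}$ for $0<q<1$. The first bound of Theorem 2ii) is therefore attained by all these Hamiltonians. ◇

**Remark 2** The proofs are unchanged for finitely many orbitals per site, if $\mathcal T$ and the moments are averaged over the orbitals at the origin. This covers tight-binding models on tilings. One groups the vertices by unit cubes and fills up each cube with decoupled orbitals of energy $0$. This adds one atom to the DOS and does not change $D_s^\pm$. ◇

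### 2.3 Diffusion exponent and Drude formula

Following [SB], the diffusion exponent $\sigma_{\rm diff}(\Delta)$ of a Borel set $\Delta$ is the infimum of all $\gamma$ such that

$$\int_1^\infty\frac{dt}{t^{1+2\gamma}}\int_0^t\frac{du}t\,\mathcal T\big(|\nabla e^{-iuH}|^2\,\Pi(\Delta)\big)<\infty .$$

For $\Delta=\mathbb R$ the inner integral is $\bar M_2(t)$. The current-current correlation measure $m$ is the positive symmetric measure on $\mathbb R^2$ given by

$$\int dm(E,E')\,f(E)g(E')=\frac1d\sum_j\mathcal T\big(\partial_jH\,f(H)\,\partial_jH\,g(H)\big).$$

Let $f_{\beta,\mu}$ be the Fermi–Dirac function. With unit charge and $\hbar=1$, Kubo's formula [SB, Section 2.8] reads

$$\sigma_{\beta,\mu}(\tau)=\frac2\tau\int_{E\ge E'}dm(E,E')\,\frac{f_{\beta,\mu}(E')-f_{\beta,\mu}(E)}{E-E'}\,\frac1{\tau^{-2}+(E-E')^2}.\tag{5}$$

We count the occupied energy windows by

$$K_\Delta(t)=\sum_{I\in\mathcal I_t}\min\{1,\ t\,\mathcal N(I\cap\Delta)\}.$$

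**Theorem 3** *Let $H\in C^2$. The constant $C$ below depends only on $d$ and on the norms of $\partial_jH$ and $\partial_j^2H$.*

**i)** *For all $t>0$, one has $\mathcal T(|\nabla e^{-itH}|^2\,\Pi(\Delta))\le C\,t\,K_\Delta(t)$. Consequently, for $0\le s<1$,*

$$\sigma_{\rm diff}(\Delta)\le\frac{1+\overline{\dim}_B(\Sigma\cap\Delta)}2,\qquad\sigma_{\rm diff}(\mathbb R)\le1-\frac{(1-s)(1-D_s^+)}2 .$$

**ii)** *For all $\beta,\tau>0$ and $\mu\in\mathbb R$,*

$$\sigma_{\beta,\mu}(\tau)\le C\beta\,K_{\mathbb R}(\tau),\qquad\int_{\mathbb R}d\mu\;\sigma_{\beta,\mu}(\tau)\le C\,K_{\mathbb R}(\tau).$$

Note that $K_{\mathbb R}(\tau)\le Z_0(\tau)\le\tau^{D_0^++o(1)}$, and that the last bound of the theorem is uniform in the temperature.

### 2.4 Optimality

**Theorem 4** *Let $d\ge1$ and $0<D<1$.*

**i)** *There is an ergodic Hamiltonian of range $1$ with $D_s^\pm=D$ for all $0\le s<1$ and*

$$\bar\gamma_q^\pm=\gamma_q^\pm=\max\Big\{D,\ 1-\frac{1-D}q\Big\}\qquad\text{for all }q>0 .$$

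*In particular $\sigma_{\rm diff}(\mathbb R)=(1+D)/2$. Moreover, $\mathcal N([E-\epsilon,E+\epsilon])\ge\epsilon^{D+o(1)}$ uniformly in $E\in\Sigma$.*

**ii)** *For every $k\ge1$ there is an ergodic $H\in C^k$ with $D_0^+\le D$ and $\bar\gamma_q^-\ge D+(1-D)/k$ for all $q>0$.*

Thus (3), (4) and Theorem 2i) cannot be improved. The case $k=1$ shows that $C^2$ cannot be replaced by $C^1$ in Theorem 3.

**Remark 3** For $q>1$, the dimension $D_{1-q}$ is defined by $\int d\mathcal N(E)\,\mathcal N([E-\epsilon,E+\epsilon])^{-q}\sim\epsilon^{-qD_{1-q}}$. In Theorem 4i) one has $D^+_{1-q}\le D<\bar\gamma_q^-$. Hence Piéchon's relation is a universal upper bound precisely for $q\le1$. ◇

**Remark 4** The results have three limitations. First, they give no improvement over the ballistic bound if the DOS has a bounded density. Second, the examples are direct sums of finite blocks. They show optimality for averaged exponents of covariant Hamiltonians, and we do not know whether (4) is optimal for Schrödinger operators when $q>1$. Third, for finite $k$ we determine the optimal bound only for $q\le1$ and for the diffusion exponent. ◇

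## 3 Perturbations of small rank

### 3.1 A maximal inequality

For $A\in\mathcal M$, let $\operatorname{rk}(A)$ be the trace of the projection onto the closure of its range. We use the following standard properties of a finite trace:

- $\operatorname{rk}(AB)\le\operatorname{rk}(B)$;
- $\mathcal T(Q\vee Q')\le\mathcal T(Q)+\mathcal T(Q')$ for projections $Q,Q'$;
- $A\mapsto\mathcal T(|A|)$ is a norm, and $\mathcal T(|A|)\le\|A\|\operatorname{rk}(A)$.

The index $\omega$ is omitted from now on.

**Lemma 1** *Let $H,H'\in\mathcal M$ be self-adjoint with $\operatorname{rk}(H-H')\le\delta$, and let $\mathcal N$ be the DOS of $H$. Then*

$$\mathbf E\sup_{|u|\le t}\big\|(e^{-iuH}-e^{-iuH'})|0\rangle\big\|^2\le49\sum_{I\in\mathcal I_t}\min\{\delta,\mathcal N(I)\}.$$

**Proof.** Replacing $H,H'$ by $tH,tH'$, we may assume $t=1$. Put $V=H-H'$ and $W_u=e^{-iuH}-e^{-iuH'}$. Denote the center of $I\in\mathcal I_1$ by $c_I$. Only finitely many $\Pi(I)$ are nonzero.

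We split each spectral subspace according to the order at which it feels $V$. Let $Q_{I,r}\in\mathcal M$ be the projection onto the closed span of the ranges of $\Pi(I)(H-c_I)^jV$ for $0\le j<r$, with $Q_{I,0}=0$. Put

$$F_{I,r}=Q_{I,r+1}-Q_{I,r},\qquad F_{I,\infty}=\Pi(I)-\sup_rQ_{I,r}.$$

These projections are mutually orthogonal and add up to $1$. For finite $r$ we have $F_{I,r}\le\Pi(I)$ and $\mathcal T(F_{I,r})\le\operatorname{rk}(\Pi(I)(H-c_I)^rV)\le\delta$. Hence the vectors $\phi_{I,r}=F_{I,r}|0\rangle$ and $\psi_r=\sum_I\phi_{I,r}$ satisfy

$$\mathbf E\,\|\psi_r\|^2=\sum_I\mathcal T(F_{I,r})\le\sum_I\min\{\delta,\mathcal N(I)\}\qquad(r<\infty).\tag{6}$$

Since $\phi_{I,r}$ lies in the range of $\Pi(I)-Q_{I,r}$, we have $V(H-c_I)^j\phi_{I,r}=0$ for $j<r$. By induction on $j$,

$$(H'-c_I)^j\phi_{I,r}=(H-c_I)^j\phi_{I,r}\qquad(0\le j\le r),\tag{7}$$

and this vector has norm at most $2^{-j}\|\phi_{I,r}\|$. In particular $W_u\psi_\infty=0$. Trivially $\|W_u\psi_0\|\le2\|\psi_0\|$.

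Now let $1\le r<\infty$ and $|u|\le1$. Put $a_r=2^{1-r}/(r-1)!$ and

$$\varrho(x)=e^{-iux}-\sum_{0\le j<r-1}\frac{(-iux)^j}{j!},\qquad\text{so that}\quad|\varrho(x)|\le\frac{|x|^{r-1}}{(r-1)!}.$$

By (7), $W_u\psi_r=\sum_Iv_I-\sum_Iv_I'$, where

$$v_I=e^{-iuc_I}\varrho(H-c_I)\phi_{I,r},\qquad v'_I=e^{-iuc_I}\varrho(H'-c_I)\phi_{I,r}.$$

The $v_I$ are mutually orthogonal, so $\|\sum_Iv_I\|\le a_r\|\psi_r\|$.

The $v_I'$ are almost orthogonal. Indeed, (7) with $j=r-1$ and $j=r$ gives

$$\|(H'-c_I+i)v_I'\|^2=\|v_I'\|^2+\|(H'-c_I)v'_I\|^2\le\tfrac54\,a_r^2\,\|\phi_{I,r}\|^2 .$$

For every real $x$ one has $\sum_I(1+(x-c_I)^2)^{-1}\le\pi\coth\pi<16/5$. The Cauchy–Schwarz inequality in a spectral representation of $H'$ therefore gives

$$\Big\|\sum_Iv_I'\Big\|^2\le\tfrac{16}5\sum_I\|(H'-c_I+i)v_I'\|^2\le4a_r^2\,\|\psi_r\|^2 .$$

Altogether,

$$\sup_{|u|\le1}\|W_u|0\rangle\|\le2\|\psi_0\|+3\sum_{r\ge1}a_r\|\psi_r\| .$$

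Take the norm in $L^2(\Omega,\mathbf P)$. The lemma follows from (6) and $2+3\sum_ra_r=2+3\sqrt e<7$. □

### 3.2 Decoupling along hyperplanes

We now cut the lattice into slabs. This is the classical device used to construct the DOS, applied here to the time evolution.

**Proof** of Theorem 1. Replace $\Omega$ by $\Omega\times\mathbb Z/L\mathbb Z$, with the uniform measure on the second factor and the action $(\omega,b)\mapsto(T^a\omega,b+a_j)$. This changes neither $\mathcal N$ nor $P_j^*$. Let $\chi_l$ be the projection onto the slab $b+lL\le n_j<b+(l+1)L$, and put $\mathcal C(A)=\sum_l\chi_lA\chi_l$. The map $\mathcal C$ preserves covariance and does not increase norms.

Suppose that $\langle n|A|n'\rangle=0$ whenever $|n_j-n_j'|>R$. Then the range of $A-\mathcal C(A)$ is supported on the sites with $n_j-b\in\{-R,\dots,R-1\}$ modulo $L$. Hence

$$\operatorname{rk}(A-\mathcal C(A))\le2R/L.\tag{8}$$

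The vector $e^{-iu\mathcal C(H)}|0\rangle$ stays in the slab containing the origin, so it vanishes for $|n_j|\ge L$. Therefore

$$P_j^*(L,t)\le\mathbf E\sup_{|u|\le t}\big\|(e^{-iuH}-e^{-iu\mathcal C(H)})|0\rangle\big\|^2 .\tag{9}$$

**i)** Apply Lemma 1 with $H'=\mathcal C(H)$ and $\delta=2R/L$.

**ii)** We approximate $H$ as in Jackson's theorem. Fix a real, even, smooth function $g(x)=\int d\kappa\,\hat g(\kappa)e^{i\kappa x}$ that is supported in $[-1,1]$ and equal to $1$ near $0$. Put

$$H_R=\int d\kappa\;\hat g(\kappa)\,e^{i\kappa X_j/R}He^{-i\kappa X_j/R}.$$

The matrix elements of $H_R$ are those of $H$ multiplied by $g((n_j-n_j')/R)$, so (8) applies to $H_R$. The function $\hat g$ has integral $1$ and all its higher moments vanish. Taylor's formula thus gives $\|H-H_R\|\le C_kR^{-k}\|\partial_j^kH\|$.

Put $H'=H-(H_R-\mathcal C(H_R))$. Then $\operatorname{rk}(H-H')\le2R/L$, and

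$$V:=H'-\mathcal C(H)=\sum_{l\ge0}({\rm id}-\mathcal C)(H_{2^{l+1}R}-H_{2^lR}).$$

Since $k\ge2$, (8) yields, with changing constants,

$$\mathcal T(|V|)\le C_k\|\partial_j^kH\|\sum_{l\ge0}(2^lR)^{-k}\,\frac{2^{l}R}L\le C_k\|\partial_j^kH\|\,\frac{R^{1-k}}L .\tag{10}$$

For $\phi_u=e^{-iuH'}|0\rangle$ and $\psi_u=e^{-iu\mathcal C(H)}|0\rangle$,

$$\Big|\frac d{du}\|\phi_u-\psi_u\|^2\Big|\le2|\langle\phi_u,V\psi_u\rangle|\le\langle\phi_u,|V|\phi_u\rangle+\langle\psi_u,|V|\psi_u\rangle .$$

By cyclicity of the trace, the right side has expectation $2\mathcal T(|V|)$. Integrating over $[-t,t]$ gives

$$\mathbf E\sup_{|u|\le t}\|\phi_u-\psi_u\|^2\le4t\,\mathcal T(|V|).\tag{11}$$

Now insert $e^{-iuH'}$ in (9) and use $\|x+y\|^2\le2\|x\|^2+2\|y\|^2$. Lemma 1 bounds the first term, and (10) and (11) bound the second. □

### 3.3 Moments of the position operator

**Proof** of Corollary 1. Choose $a$ and $\epsilon>0$ with $\dim_P\mathcal N<a<\gamma-\epsilon$. Apply Theorem 1ii) with $L=\lceil t^\gamma\rceil$, $R=\lceil t^\epsilon\rceil$ and $k>1+1/\epsilon$. The last term tends to $0$.

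Let $S_t$ be the set of $E$ with $\mathcal N([E-1/t,E+1/t])\ge t^{-a}$. Then $\mathcal N(S_t)\to1$. An interval $I\in\mathcal I_t$ meeting $S_t$ has, together with its two neighbors, mass at least $t^{-a}$. There are thus at most $3t^a$ such intervals, and

$$\sum_I\min\{R/L,\mathcal N(I)\}\le3t^aR/L+1-\mathcal N(S_t)\to0 .$$

□

**Proof** of Theorem 2. Let $t\ge2$. If $H\in C^k$, Duhamel's formula and induction give $\|\partial_j^ke^{-iuH}\|\le C(1+|u|)^k$. Since $X_j|0\rangle=0$, this implies the ballistic bound

$$M_{2k}^*(t)\le Ct^{2k}.\tag{12}$$

**i)** A dyadic decomposition gives

$$M_q^*(t)\le C\sum_j\sum_{l\ge0}2^{lq}\,P_j^*(2^l,t).$$

For $q<1$ and $x,y>0$ one has $\sum_l2^{lq}\min\{2^{-l}x,y\}\le C_q\,x^qy^{1-q}$. We insert Theorem 1ii), where the last term may be replaced by its minimum with $1$. The result is that, for every $R$,

$$M_q^*(t)\le C\big(R^qZ_{1-q}(t)+(tR^{1-k})^q\big).\tag{13}$$

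For $q=1$, (13) holds with an additional factor $\log t$. Indeed, each term with $2^l\le t^2$ is bounded by the right side of (13). The other terms have a bounded sum, because $P_j^*(L,t)\le Ct^2/L^2$ by (12).

Write $Z_{1-q}(t)=t^{qD(t)}$, so that $0\le D(t)\le1+o(1)$. Choose $R=\lceil t^{(1-D(t))/k}\rceil$. Then (13) becomes

$$M_q^*(t)\le t^{\,q\,[D(t)+(1-D(t))/k]+o(1)} .$$

Taking upper and lower limits proves the claim.

**ii)** Letting $k\to\infty$ in i) gives the first inequality. For $p<q<2k$, Hölder's inequality yields

$$M_q^*\le(M_p^*)^\theta(M_{2k}^*)^{1-\theta},\qquad\theta=\frac{2k-q}{2k-p}.$$

Using (12) and letting $k\to\infty$, we get $q\gamma_q^\pm\le p\gamma_p^\pm+q-p$. Together with the first inequality, this is the second one. Finally, (4) follows from $p=\min\{1,q\}$ and $D_s^\pm\le D_0^\pm$. □

## 4 Bounds on the current-current correlation measure

For the second moment there is a shorter argument that needs only two derivatives. It starts from the $f$-sum rule, which is classical; see [KM] for the Anderson model. We apply it to a function that increases essentially within a single energy window.

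**Lemma 2** *If $H\in C^2$ and $I\in\mathcal I_t$, then*

$$\int_{I\times\mathbb R}dm(E,E')\,\min\{t,|E-E'|^{-1}\}\le6\max_j\|\partial_j^2H\| .$$

**Proof.** For a polynomial $f$, the Leibniz rule and $\mathcal T\circ\partial_j=0$ give the sum rule

$$\int dm(E,E')\,\frac{f(E)-f(E')}{E-E'}=\frac1d\sum_j\mathcal T(\partial_jH\,\partial_jf(H))=-\frac1d\sum_j\mathcal T(\partial_j^2H\,f(H)).$$

The outer identity extends to continuously differentiable $f$ by approximation on an interval containing $\Sigma$.

Take $f(E)=\frac2\pi\arctan(t(E-c_I))$, where $c_I$ is the center of $I$. As $|f|\le1$, the right side is at most $\max_j\|\partial_j^2H\|$. The difference quotient is positive everywhere. Moreover, $f'\ge8t/(13\pi)>t/6$ within distance $1/t$ of $I$. For $E\in I$ the quotient is therefore at least $\frac16\min\{t,|E-E'|^{-1}\}$. □

**Proof** of Theorem 3. For every Borel set $S$, the definition of $m$ gives $m(S\times\mathbb R)\le\max_j\|\partial_jH\|^2\,\mathcal N(S)$. Hence the integral of $\min\{t,|E-E'|^{-1}\}^2$ over $(I\cap\Delta)\times\mathbb R$ is at most $Ct^2\mathcal N(I\cap\Delta)$. By Lemma 2 it is also at most $Ct$. Summing the smaller of the two bounds over $I$, we obtain

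$$\int_{\Delta\times\mathbb R}dm(E,E')\,\min\{t,|E-E'|^{-1}\}^2\le C\,t\,K_\Delta(t).\tag{14}$$

**i)** As in [SB], Duhamel's formula gives

$$\mathcal T(|\nabla e^{-itH}|^2\,\Pi(\Delta))=d\int_{\Delta\times\mathbb R}dm(E,E')\,\frac{2-2\cos((E-E')t)}{(E-E')^2}.$$

This is at most $4d$ times the left side of (14). The bounds on the exponents follow because $K_\Delta(t)$ is at most the number of $I\in\mathcal I_t$ meeting $\Sigma\cap\Delta$, and because $K_{\mathbb R}(t)\le t^sZ_s(t)$.

**ii)** In (5), the last factor is at most $\min\{\tau,|E-E'|^{-1}\}^2$. The difference quotient of $f_{\beta,\mu}$ lies in $[0,\beta/4]$, and its integral over $\mu$ equals $1$. Both claims now follow from (14). □

## 5 Example: Hamiltonians attaining the bounds

### 5.1 Chains of conducting blocks

We call a real symmetric matrix $B$ of size $3\ell-1$ an *$(\ell,G,g)$-block* if it has $G$ simple eigenvalues with the following two properties.

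- Each of them is at distance at least $g$ from the rest of the spectrum.
- Each of their normalized eigenvectors has weight $1/3$ on $\{1,\dots,\ell-1\}$ and weight $1/3$ on $\{2\ell+1,\dots,3\ell-1\}$.

**Lemma 3** *For an $(\ell,G,g)$-block and $t\ge25/g$,*

$$\int_0^t\frac{du}t\sum_{|n-n'|\ge\ell}|\langle n|e^{-iuB}|n'\rangle|^2\ge\frac G{100}.$$

**Proof.** Let $\Theta,\Theta'$ be the projections onto the two sets of sites. For each of the $G$ eigenvalues $E$, choose $\lambda\in(2\pi/t)\mathbb Z$ with $|E-\lambda|\le\pi/t$. These $\lambda$ are distinct.

The Fourier coefficient of $u\mapsto\Theta'e^{-iuB}\Theta$ on $[0,t]$ corresponding to $\lambda$ is $\Theta'\zeta(B-\lambda)\Theta$, where $\zeta(x)=t^{-1}\int_0^te^{-iux}du$. We have $|\zeta(E-\lambda)|\ge2/\pi$, while $|\zeta(E'-\lambda)|\le2/(tg-\pi)$ at every other eigenvalue $E'$. The coefficient therefore has norm at least

$$\frac2{3\pi}-\frac2{25-\pi}>\frac1{10}.$$

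Bessel's inequality for the Hilbert–Schmidt norm concludes the proof. □

Let $(B_a)$ be a countable family of real symmetric matrices of norm at most $2$ and sizes $|a|$. Let $w_a>0$ be weights with sum $1$. Tile $\mathbb Z$ with independent intervals, the type $a$ having length $|a|$ and probability proportional to $w_a/|a|$. We take the stationary version of this renewal process. It is a tower over a Bernoulli shift, hence ergodic. The origin lies in an interval of type $a$ with probability $w_a$, at a uniformly distributed position.

Let $H$ be the direct sum of the corresponding matrices $B_a$. For $d>1$ take $H\otimes1$, and let the other translations act trivially on $\Omega$. The spectrum $\Sigma$ is the closure of the union of the spectra of the $B_a$. If $B_a$ is an $(\ell,G,g)$-block, Lemma 3 gives

$$\bar M_q(t)\ge\frac{w_a\,G\,\ell^{q-1}}{300}\qquad(t\ge25/g).\tag{15}$$

### 5.2 Slow blocks

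For $i\ge2$, put $\ell_i=2^i$ and $h_i=\ell_i^{1-1/D}$. Let $B_i$ be the free chain with $3\ell_i-1$ sites and hopping amplitude $h_i$. Its eigenvalues are $2h_i\cos(\pi j/3\ell_i)$, with eigenvectors $\sin(\pi jn/3\ell_i)$.

Consider the indices $j\in3\mathbb Z$ with $\pi/4\le\pi j/3\ell_i\le3\pi/4$. Their eigenvectors have $\ell_i$-periodic modulus, and their eigenvalues are at distance at least $h_i/\ell_i$ from all others. Hence $B_i$ is an $(\ell_i,\ell_i/2,\ell_i^{-1/D})$-block.

Suppose that $B_i$ has weight proportional to $i^{-2}$. Using (15) with the largest admissible $i$, we get

$$\bar M_q(t)\ge t^{qD-o(1)}.\tag{16}$$

The union of the spectra of the $B_i$ has upper box dimension at most $D$. Indeed, there are $O(\log(1/\epsilon))$ blocks with $h_i\ge\epsilon$. The number of intervals of length $\epsilon$ needed to cover the spectrum of each of them is at most

$$\min\{3\ell_i,\ 5h_i/\epsilon\}\le5\,\ell_i^{1-D}(h_i/\epsilon)^D=5\epsilon^{-D}.$$

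The spectra of all other blocks lie in $[-2\epsilon,2\epsilon]$.

**Proof** of Theorem 4ii). Put $R_i=\lceil h_i^{-1/k}/i\rceil$. Replace $B_i$ by $R_i$ interleaved copies of itself, so that the hopping connects sites at distance $R_i$. Use only these blocks, with weights proportional to $i^{-2}$. The spectra are unchanged, so $D_0^+\le D$.

The derivatives of the $i$-th block up to order $k$ have norm at most $2h_iR_i^k$, which tends to $0$. Hence $H\in C^k$. All displacements are multiplied by $R_i$, so (15) gains a factor $R_i^q$. For the index $i$ used in (16), $R_i=t^{(1-D)/k-o(1)}$. The claim follows. □

### 5.3 Fast blocks

For $q>1$ we need blocks in which a few states move almost ballistically while the whole spectrum remains thin. As for Julia sets [BBM], we obtain them by composing polynomials. The factors are of Bernstein–Szegő type [Sze].

**Lemma 4** *For every large $N$ there is a real polynomial $p_N$ of degree $N$, with positive leading coefficient, such that $p_N^{-1}([-2,2])$ consists of $N$ disjoint intervals (bands) contained in $[-2,2]$. If $\lambda_{N,j}$ is the maximum of $1/|p_N'|$ on the $j$-th band, then:*

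**i)** *$\lambda_{N,j}\le1/N$, and for each $s>D$ one has $\sum_j\lambda_{N,j}^s\le1$ when $N$ is large enough.*

**ii)** *On at least $N^D/10$ bands, $|p_N'|\le\Lambda_N$, where $\Lambda_N=N^{1+o(1)}$.*

**Proof.** Put $\delta=N^{D-1}$, $r=1-\delta$ and $b=\lfloor\sqrt{\log N}\rfloor$. For $z=e^{i\theta}$ and $x=2\cos\theta$, $0\le\theta\le\pi$, write

$$4\delta^{-b}z^{N-2b}(z^2+r)^b=A(\theta)e^{i\varphi(\theta)},\qquad p_N(x)=A(\theta)\cos\varphi(\theta),$$

with $A>0$, $\varphi$ continuous and $\varphi(0)=0$. Then $p_N$ is a real polynomial of degree $N$ with positive leading coefficient. All $N$ zeros of the polynomial in $z$ lie in the unit disc, so $\varphi(\pi)=N\pi$. A direct calculation gives

$$A=4\Big(1+\frac{rx^2}{\delta^2}\Big)^{b/2},\qquad\frac{A'}A+i\varphi'=iN-\frac{2ibr}{z^2+r}=iN+o(N),$$

uniformly in $\theta$, because $b/\delta=o(N)$.

The points where $\varphi\in\pi\mathbb Z$ thus divide $[0,\pi]$ into $N$ cells of length $(1+o(1))\pi/N$. At these points $p_N$ alternates in sign and has modulus $A\ge4$. As the degree is $N$, each cell contains exactly one band, and there are no other preimages.

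On a band $|\cos\varphi|\le1/2$, so that $NA/2\le|dp_N/d\theta|\le2NA$ for large $N$. Since $|dx/d\theta|=2\sin\theta$, it follows that on the bands

$$|p_N'(x)|\ge N\Big(1+\frac{rx^2}{\delta^2}\Big)^{b/2},\qquad\text{and}\qquad|p'_N(x)|\le2NA\ \ \text{ if }|x|\le1 .$$

**i)** The first inequality gives $\lambda_{N,j}\le1/N$. On the $l$-th cell to either side of the one containing $\pi/2$, we have $|x|\ge c(l-1)/N$ with an absolute constant $c>0$. Once $bs\ge2$,

$$\sum_j\lambda_{N,j}^s\le CN^{-s}\sum_{l\ge0}\Big(1+\frac{l^2}{(N\delta)^2}\Big)^{-1}\le CN^{D-s}.$$

**ii)** At least $N^D/10$ cells lie in $|\theta-\pi/2|\le\delta/2$. On them $|x|\le\delta$, so we may take $\Lambda_N=8N\,2^{b/2}$. □

Fix a large $N_0$ and put $P_i=p_{N_0+i}\circ\dots\circ p_{N_0+1}$. Its degree $\nu_i$ satisfies $\log\nu_{i+1}/\log\nu_i\to1$. The set $P_i^{-1}([-2,2])$ consists of $\nu_i$ disjoint bands, labelled by words $v=(j_1,\dots,j_i)$. The band of a word lies inside the bands of its prefixes. Its length is at most $4\lambda(v)$, where $\lambda(v)=\prod_l\lambda_{N_0+l,j_l}$.

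**Lemma 5** *Let $F=\{0,\pm1,\pm\sqrt3,\pm2\}$. The set $\bigcup_iP_i^{-1}(F)$ has upper box dimension at most $D$.*

**Proof.** Fix $s>D$. By Lemma 4i), the sum of $\lambda(v)^s$ over the words with $i$ letters is bounded uniformly in $i$.

Call $v$ wide if $\lambda(v)\ge\epsilon$; the empty word is wide. Wide words have at most $\log_2(1/\epsilon)$ letters. Hence there are $O(\epsilon^{-s}\log(1/\epsilon))$ of them, and they have $O(\epsilon^{-s}\log^2(1/\epsilon))$ extensions by one letter.

Each band of $P_i$ contains seven points of $P_i^{-1}(F)$. If its word is not wide, it lies inside the band of its shortest prefix that is not wide. That prefix extends a wide word by one letter, and its band has length at most $4\epsilon$. The set is therefore covered by $O(\epsilon^{-s}\log^2(1/\epsilon))$ intervals of length $4\epsilon$. □

We use the solution of the inverse problem for periodic Jacobi matrices [vM; Tes, Chapter 8].

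**Theorem** *Let $P$ be a real polynomial of degree $\nu$ with positive leading coefficient, such that $P^{-1}([-2,2])$ consists of $\nu$ disjoint real intervals. Choose one point in the closure of each of the $\nu-1$ gaps. Then there is a $\nu$-periodic Jacobi matrix with discriminant $P$ whose restriction to $\{1,\dots,\nu-1\}$ has the chosen points as eigenvalues.*

Apply this to $P_i$, choosing an endpoint of each gap, and write $\nu=\nu_i$. Let $B_i'$ be the restriction of the resulting matrix to $\{1,\dots,6\nu-1\}$. Let $y_E$ be the solution of the difference equation with $y_E(0)=0$ and $y_E(1)=1$. The Cayley–Hamilton theorem for the monodromy matrix gives

$$y_E(n+2\nu)=P_i(E)\,y_E(n+\nu)-y_E(n).$$

Consequently $y_E(6\nu)=y_E(\nu)\sin6\vartheta/\sin\vartheta$, where $P_i(E)=2\cos\vartheta$. The eigenvalues of $B_i'$ are the zeros of $y_E(6\nu)$. They are simple and belong to $P_i^{-1}(F)$. In particular $\|B'_i\|\le2$.

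If $P_i(E)=0$, then $y_E(n+2\nu)=-y_E(n)$. So $E$ is an eigenvalue, and its eigenvector has equal weights on the three thirds of the block.

Now consider the words all of whose letters label bands as in Lemma 4ii). Their number $G_i$ is at least $\nu_i^{D-o(1)}$. On their bands, the chain rule gives

$$|P_i'|\le g_i^{-1}:=\prod_{l=1}^i\Lambda_{N_0+l}=\nu_i^{1+o(1)}.$$

The zero of $P_i$ in such a band is at distance at least $g_i$ from all other points of $P_i^{-1}(F)$. Hence $B_i'$ is a $(2\nu_i,G_i,g_i)$-block.

Suppose that $B_i'$ has weight proportional to $i^{-2}$. For large $t$, the largest $i$ with $25/g_i\le t$ satisfies $\nu_i=t^{1-o(1)}$. Then (15) gives

$$\bar M_q(t)\ge t^{q-1+D-o(1)}.\tag{17}$$

**Proof** of Theorem 4i). Let $\Sigma$ be the closure of the union of the spectra of all $B_i$ and $B'_i$. By Section 5.2 and Lemma 5, its upper box dimension is at most $D$. Choose $2^{-i}$-dense subsets $S_i\subset\Sigma$ with at most $2^{i(D+o(1))}$ points.

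We assemble $H$ from the following blocks, with a normalizing constant $c$:

- the $B_i$ and the $B'_i$, with weights $c\,i^{-2}$;
- the points of $S_i$, seen as $1\times1$ matrices, with weights $c\,i^{-2}/|S_i|$.

Then $H$ has range $1$ and spectrum $\Sigma$. The $1\times1$ blocks ensure that $\mathcal N([E-\epsilon,E+\epsilon])\ge\epsilon^{D+o(1)}$ uniformly on $\Sigma$. By (16), (17) and (4),

$$\max\Big\{D,1-\frac{1-D}q\Big\}\le\bar\gamma_q^-\le\gamma_q^+\le\max\Big\{D,1-\frac{1-D}q\Big\},$$

which determines all four exponents. Finally, for $0<q\le1$, Theorem 2ii) gives $D=\gamma_q^-\le D^-_{1-q}\le D^+_{1-q}\le D$. □

## 6 References

[BBM] J. Bellissard, D. Bessis, P. Moussa, Chaotic states of almost periodic Schrödinger operators, Phys. Rev. Lett. 49 (1982), 701.

[BGS] J. Bellissard, I. Guarneri, H. Schulz-Baldes, Phase-averaged transport for quasi-periodic Hamiltonians, Commun. Math. Phys. 227 (2002), 515.

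[BGT1] J.-M. Barbaroux, F. Germinet, S. Tcheremchantsev, Fractal dimensions and the phenomenon of intermittency in quantum dynamics, Duke Math. J. 110 (2001), 161.

[BGT2] J.-M. Barbaroux, F. Germinet, S. Tcheremchantsev, Generalized fractal dimensions: equivalences and basic properties, J. Math. Pures Appl. 80 (2001), 977.

[BLS] J. Breuer, Y. Last, Y. Strauss, Eigenvalue spacings and dynamical upper bounds for discrete one-dimensional Schrödinger operators, Duke Math. J. 157 (2011), 425.

[BSB] J.-M. Barbaroux, H. Schulz-Baldes, Anomalous quantum transport in presence of self-similar spectra, Ann. Inst. H. Poincaré Phys. Théor. 71 (1999), 539.

[Cao] J. Cao, Almost sure frequency independence of the transport exponents of Sturmian Hamiltonians, arXiv:2612.42248.

[Com] J.-M. Combes, Connections between quantum dynamics and spectral properties of time-evolution operators, in: Differential Equations with Applications to Mathematical Physics, Academic Press, 1993.

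[DT] D. Damanik, S. Tcheremchantsev, Upper bounds in quantum dynamics, J. Amer. Math. Soc. 20 (2007), 799.

[ET] J. T. Edwards, D. J. Thouless, Numerical studies of localization in disordered systems, J. Phys. C 5 (1972), 807.

[GSB] I. Guarneri, H. Schulz-Baldes, Upper bounds for quantum dynamics governed by Jacobi matrices with self-similar spectra, Rev. Math. Phys. 11 (1999), 1249.

[Gua] I. Guarneri, Spectral properties of quantum diffusion on discrete lattices, Europhys. Lett. 10 (1989), 95.

[KKL] R. Killip, A. Kiselev, Y. Last, Dynamical upper bounds on wavepacket spreading, Amer. J. Math. 125 (2003), 1165.

[KL] A. Kiselev, Y. Last, Solutions, spectrum, and dynamics for Schrödinger operators on infinite domains, Duke Math. J. 102 (2000), 125.

[KM] A. Klein, P. Müller, The conductivity measure for the Anderson model, arXiv:0709.3498.

[Lan] R. Landauer, Spatial variation of currents and fields due to localized scatterers in metallic conduction, IBM J. Res. Dev. 1 (1957), 223.

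[Las] Y. Last, Quantum dynamics and decompositions of singular continuous spectra, J. Funct. Anal. 142 (1996), 406.

[Man] G. Mantica, Quantum intermittency in almost-periodic lattice systems derived from their spectral properties, Physica D 103 (1997), 576.

[Pie] F. Piéchon, Anomalous diffusion properties of wave packets on quasiperiodic chains, Phys. Rev. Lett. 76 (1996), 4372.

[RJLS] R. del Rio, S. Jitomirskaya, Y. Last, B. Simon, Operators with singular continuous spectrum IV, J. Anal. Math. 69 (1996), 153.

[SB] H. Schulz-Baldes, J. Bellissard, Anomalous transport: a mathematical framework, Rev. Math. Phys. 10 (1998), 1; arXiv:cond-mat/9706239.

[Sim] B. Simon, Absence of ballistic motion, Commun. Math. Phys. 134 (1990), 209.

[SS] M. Shamis, S. Sodin, Upper bounds on quantum dynamics in arbitrary dimension, arXiv:2111.10902.

[Sze] G. Szegő, Orthogonal Polynomials, Amer. Math. Soc., 1939.

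[Tes] G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.

[vM] P. van Moerbeke, The spectrum of Jacobi matrices, Invent. Math. 37 (1976), 45.
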